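\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\left\langle #1\right\rangle_v}
\newcommand{\aav}[1]{\left\langle\!\!\left\langle #1\right\rangle\!\!\right\rangle_v}
\newcommand{\jk}{\langle k\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
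\title[A vortex ring approaching a no-slip wall]{The Navier--Stokes equations in $\R^3_+$ with vortex filament initial data: a ring approaching a no-slip wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero-viscosity limit of the three-dimensional Navier--Stokes equations in a half-space with the no-slip condition, when the initial vorticity is a circular filament that travels towards the wall. We construct a smooth axisymmetric solution and describe it until the ring reaches any prescribed positive height. The distance travelled need not be small. The vorticity is split into a ring, a wall layer and an exponentially small transition part, and each is estimated in its own region. We prove that the core is asymptotically Gaussian, that its center follows Dyson's ring-and-image system with Saffman's self-induced speed, and that the wall carries an explicit Stokes layer.
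\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem and related results}
This paper concerns a thin vortex ring that moves head-on towards a rigid wall at high Reynolds number. The fluid fills $\R^3_+=\{z>0\}$ and obeys
\begin{equation}\label{NS}
\pa_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0,\qquad u|_{z=0}=0 .
\end{equation}
We consider axisymmetric flows without swirl, $u=u^re_r+u^ze_z$, and write $x=(r,z)$. The scalar vorticity $\om=\pa_ru^z-\pa_zu^r$ satisfies
\begin{equation}\label{vort}
\pa_t\om+\pa_r(u^r\om)+\pa_z(u^z\om)=\nu\big(\pa_r^2\om+\pa_z^2\om+\pa_r(\om/r)\big).
\end{equation}
In the whole space, the velocity is recovered through the kernel $K=r^{-1}(\pa_z,-\pa_r)\cG$, where
\[
\cG(x,x')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad
F(s)=\int_0^\pi\frac{\cos\phi\,d\phi}{\sqrt{2-2\cos\phi+s}} .
\]
The initial datum is a circular filament at height $H>0$:
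\begin{equation}\label{data}
\om_0=\delta_{(1,H)},\qquad u_0(x)=K(x,(1,H))-K(x,(1,-H)).
\end{equation}
The radius and the circulation have been scaled to one, so $1/\nu$ is the Reynolds number. With our sign convention the ring moves downwards.

The impact of a ring on a wall is a basic experiment on vortex--boundary interaction \cite{WSCD,OV}. The ring approaches and widens, as in Dyson's inviscid model \cite{Dy}, and it creates a layer of opposite vorticity on the wall. Close to the wall this layer separates and the ring rebounds.

In the whole space, the solution issued from a circular filament exists \cite{FS} and is unique among axisymmetric flows \cite{GS2}. Gallay and \v Sver\'ak \cite{GS3} proved that, for small $\nu$, it has a Gaussian core and moves with Saffman's speed \cite{Sa} up to times $\nu^{-\sigma}$, for a small $\sigma>0$. Rings of positive initial thickness are treated in \cite{BCM,GJZ} for ideal fluids and in \cite{BuCM} for small viscosity. See \cite{FIV} for non-circular filaments.

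With a no-slip wall, the inviscid limit is known for short times when the data are analytic \cite{SC,NN}, analytic near the boundary \cite{KVW,BNNT}, or regular with vorticity supported away from it \cite{Ma,FTZ}. These theorems require bounds on the data that fail for a thin ring.

For singular data, the known results that we are aware of are two-dimensional. Dalibard and Gallay \cite{DG} and Wang, Yue and Zhang \cite{WYZ1} constructed the flow issued from a point vortex in a half-plane. In \cite{WYZ2}, Wang, Yue and Zhang proved that for a short time it converges to a Lamb--Oseen vortex matched with a Prandtl layer. This extends Gallay's theorem \cite{Ga} for the whole plane.

To our knowledge, no theorem describes a vortex filament near a no-slip wall at high Reynolds number in three dimensions. There are three new obstacles. The speed of the ring diverges as $\nu\to0$. The velocity near the wall changes at the same divergent rate. Finally, smoothness has to be proved, since the regularity theory of \cite{Ka} does not cover the point where the axis meets the wall.

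We now define the objects that describe the flow. Put
\[
\Lambda(t)=\log\frac1{\sqrt{\nu t}},\qquad Z_0(t)=H-\frac1{4\pi}\int_0^t\Lambda(s)\,ds .
\]
Thus $Z_0$ is the height given by Kelvin's law. Fix any $\delta\in(0,H)$ and let $T$ be the first time at which $Z_0(T)=\delta$. Then $T\sim8\pi(H-\delta)/|\log\nu|$ as $\nu\to0$.

Let $V(r,z)=-K((r,z),(r,-z))$ be the velocity induced on a ring by its mirror image. The Dyson--Saffman trajectory starts from $(1,H)$ and solves
\begin{equation}\label{DS}
R'=V^r(R,Z),\qquad Z'=-\frac1{4\pi R}\Big(\log\frac R{\sqrt{\nu t}}+\hat v\Big)+V^z(R,Z),
\end{equation}
where $\hat v=\frac32\log2+\frac12(\gamma_E-1)$ and $\gamma_E$ is Euler's constant. For small $\nu$ it exists on $[0,T]$, with $R=1+O(t)$ and $Z=Z_0+O(t)$.

Let $g_\tau$ and $G_\tau$ be the heat kernels at time $\tau$ in one and two dimensions. An ideal filament at $(1,Z_0(t))$ induces the slip velocity $U_0(t,r)=2K^r((r,0),(1,Z_0(t)))$ on the wall. The associated Stokes layer is
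\begin{equation}\label{omS}
\om_S(t,r,z)=-2g_{\nu t}(z)U_0(0,r)-2\int_0^tg_{\nu(t-s)}(z)\,\pa_sU_0(s,r)\,ds .
\end{equation}

\begin{theorem}\label{main}
Let $0<\delta<H$, $d=\delta/10$ and $\cK=[\frac12,\frac32]\times[8d,H+1]$. There are $\nu_0,C,c>0$ with the following property. For $0<\nu<\nu_0$, system \eqref{NS} has an axisymmetric solution without swirl that is smooth on $(0,T]\times\overline{\R^3_+}$, satisfies $\|u(t)\|_{L^2}^2\le C\Lambda(t)$, and tends to $u_0$ in $L^1_{\rm loc}$ as $t\to0$. There are points $X(t)$ such that
\begin{equation}\label{thm1}
\lim_{\nu\to0}\ \sup_{0<t\le T}\Big(\int_\cK\big|\om(t,x)-G_{\nu t}(x-X(t))\big|\,dx+|\log\nu|\,\big|X(t)-(R(t),Z(t))\big|\Big)=0 .
\end{equation}
Moreover, for $0<t\le T$,
\begin{align}
\int_{\{z\ge d\}\setminus\cK}\om(t,x)^2\,r\,dx&\le Ce^{-c/(\nu t)},\label{thm2}\\
\int_0^d\sup_{r>0}|\om-\om_S|(t,r,z)\,dz&\le\frac C{|\log\nu|}.\label{thm3}
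\end{align}
\end{theorem}

\begin{remark}
The wall widens the ring by an amount of order $1/|\log\nu|$, and Saffman's constant shifts it by the same order. Both effects are therefore detected by \eqref{thm1}. The layer $\om_S$ has size one in the norm of \eqref{thm3}. The time $T$ is short because the ring is fast, but the theorem covers the whole approach from height $H$ to height $\delta$.
\end{remark}

\begin{remark}
The height $\delta$ is arbitrary but fixed, so separation and rebound are not described. We obtain no rate in \eqref{thm1}, and we do not claim uniqueness for the datum \eqref{data}. The estimates are proved for the unique strong solutions with the regularized data of Section~\ref{s2}, and they hold for every limit of these solutions.
\end{remark}

\subsection{The key ingredients}

\subsubsection{Three components and their matching}
The scheme is that of \cite{WYZ2}. The vorticity is split into a core, a wall layer and a transition part. The wall sees the core only through an analytic slip velocity, and the core sees the layer only through a smooth field of size $\sqrt{\nu t}$. The transition part is so small that it absorbs the cost of the analytic and Gaussian weights.

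In \cite{WYZ2} this is carried out around a matched asymptotic expansion. We use no expansion. The slip velocity has time derivative of size $\Lambda$, so its total variation on $[0,T]$ is bounded, and the wall estimate needs nothing more.

\subsubsection{Strategies near the ring}
The ring is first confined to a neighborhood of its path by an iteration in the spirit of \cite{ISG}, based on the symmetrization in \cite{Sc}. As in \cite{BCM}, concentration then follows from a lower bound on the energy. Here the dissipated energy is unbounded, so the dissipation must be estimated with the sharp constant. We do this by the logarithmic Sobolev method of Carlen and Loss \cite{CL}. The Gaussian is identified as the case of equality, an idea that appears with a different conserved quantity in \cite{GGL}.

\subsubsection{Strategies near the boundary}
We use norms that are analytic in the horizontal variables and integrable in $z$, as in \cite{Ma,NN,KVW,WYZ2}. The Stokes problem is solved by a factorization related to Ukai's formula \cite{Uk}. The analytic weight is truncated at the frequency where viscosity takes over, so our norms are finite for any strong solution.

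\subsection{Notations}
\begin{enumerate}
\item We write $\tau=\nu t$, $\eps=\sqrt\tau$ and $G=G_1$. Note that $t\Lambda(t)\le\int_0^T\Lambda\le C$.
\item Norms of scalar functions of $x$ are taken with $dx=dr\,dz$. Norms of vector fields are three-dimensional. The horizontal part of $u$ is $u^h$, a hat denotes the horizontal Fourier transform, and $\jk=1+|k|$.
\item $\cK'=[\frac14,2]\times[6d,H+3]$. The cut-off $\zeta(x)$ equals $1$ near $\cK$ and is supported in the interior of $\cK'$. The cut-off $\chi(z)$ equals $1$ for $z\le2d$ and $0$ for $z\ge3d$. The cut-off $\chi_1(z)$ equals $1$ for $z\le d/8$ and $0$ for $z\ge d/4$. All take values in $[0,1]$.
\item $C$ and $c$ depend only on $H$ and $\delta$. The constant $C_*$ may also depend on three parameters $\rho_0,\Theta,M$, which are fixed in Section~\ref{s7}. The viscosity is taken small last.
\item A quantity is \emph{negligible} if it is at most $e^{-c/\tau}$. We write $O(\tau^\infty)$ for a quantity that is $O(\tau^n)$ for every $n$. The symbol $o(1)$ refers to $\nu\to0$, uniformly in all time parameters.
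\end{enumerate}

\section{Regularized solutions in the half-space}\label{s2}

\subsection{The vorticity as a horizontal field}
Set $W=\om e_r$. Equation \eqref{vort} becomes $\cL W=0$, where
\begin{equation}\label{L}
\cL W:=\pa_tW+\pa_z(u^zW)+\nabla_h(u^h\cdot W)-\nu\Delta W=\pa_tW+u\cdot\nabla W-\frac{u^r}rW-\nu\Delta W .
\end{equation}
The Biot--Savart law of the half-space reads $u^h=\pa_zA$, $u^z=-\dv_hA$, with
\begin{equation}\label{BS}
\hat A(k,z)=\int_0^\infty\frac{e^{-|k||z-z'|}-e^{-|k|(z+z')}}{2|k|}\,\hat W(k,z')\,dz' .
\end{equation}
It follows that $\|u\|_{L^2}^2=\|\nabla A\|_{L^2}^2=\int A\cdot W$, and
\begin{equation}\label{BS2}
|\hat u^h(k,z)|,\ |\hat u^z(k,z)|\le\int_0^\infty e^{-|k||z-z'|}|\hat W(k,z')|\,dz' .
\end{equation}
Define
\[
\cT f(k,z)=\int_z^\infty e^{-|k|(z'-z)}f(k,z')\,dz' .
\]
This operator inverts $|k|-\pa_z$ and commutes with $\pa_z$. The slip velocity of \eqref{BS} is $\hat u^h(k,0)=\cT\hat W(k,0)$.

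\subsection{The Stokes layer}
Let $U(t,k)$ have bounded variation in $t\ge0$, and extend it by zero to $t<0$. With $E(\sigma,z)=\operatorname{erfc}(z/2\sqrt{\nu\sigma})$, put
\begin{equation}\label{SU}
S[U]=-(|k|-\pa_z)\Big(\chi_1(z)\int_{[0,t]}E(t-s,z)\,dU(s)\Big).
\end{equation}
Then $\cT S[U](t,k,0)=-U(t,k)$. So the layer $S[U]$ cancels the slip $U$.

\subsection{The regularized data}
Let $0<t_0<\nu$, $\tau_0=\nu t_0$ and $X_0=(1,Z_0(t_0))$. Define
\[
\om^{\rm in}(x)=c_0\,\chi\big(3d\,\tau_0^{-1/3}|x-X_0|\big)\,G_{\tau_0}(x-X_0),\qquad\int\om^{\rm in}dx=1 .
\]
This function is supported within $\tau_0^{1/3}$ of $X_0$, and $c_0=1+O(\tau_0^\infty)$. Let $U^{\rm in}(k)$ be its slip velocity, regarded as constant for $t\ge0$. We prescribe
\[
\hat W(t_0)=\widehat{\om^{\rm in}e_r}+S[U^{\rm in}](t_0).
\]
The corresponding velocity belongs to every $H^j(\R^3_+)$ and vanishes on the wall.

By the standard theory \cite{So}, there is a unique maximal strong solution for $t\ge t_0$. It is axisymmetric without swirl, and smooth for $t>t_0$. It is continuous in $H^2$ together with all its horizontal derivatives. It can be continued as long as $\|u\|_{L^\infty}$ stays bounded. All estimates below are uniform in $t_0$.

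\section{Proof of the zero-viscosity limit}

\subsection{The three components}
Extend $u$ by zero to $z<0$; it remains divergence free. Let $\tilde\om=r\tilde\xi$, where $\tilde\xi$ solves the linear problem
\[
\pa_t\tilde\xi+u\cdot\nabla\tilde\xi=\nu\big(\Delta+\tfrac2r\pa_r\big)\tilde\xi\quad\text{in }\R^3,\qquad\tilde\xi(t_0)=\om^{\rm in}/r .
\]
Then $\tilde\om$ solves \eqref{vort} with the given velocity $u$. We set
\[
\om_v=\zeta\tilde\om,\qquad\om_b=\chi\om,\qquad\om_m=\om-\om_v-\om_b .
\]
The corresponding horizontal fields satisfy
\begin{equation}\label{three}
\cL W_v=Q_v,\qquad\cL W_b=Q_b,\qquad\cL W_m=-Q_v-Q_b .
\end{equation}
Here $Q_v=[\cL,\zeta](\tilde\om e_r)$ and $Q_b=[\cL,\chi]W$ are supported where the cut-offs vary. Note that $\om_m$ vanishes for $z\le2d$ and at $t=t_0$. The velocity splits as
\[
u=u_v+u_v^*+u_b+u_m .
\]
The field $u_v=\int K(\cdot,x')\om_v(x')\,dx'$ is the whole-space velocity of the ring, and $u_v^*$ is that of its image. The fields $u_b$ and $u_m$ are given by \eqref{BS}.

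\subsection{Energy functionals}
For functions $a(k)$ and $f(k,z)$, and for $\lambda\ge0$, set
\[
\|a\|_\cA=\sup_{k_0\in\R^2}\langle k_0\rangle^3\|a\|_{L^2(|k-k_0|\le1)},\qquad
[f]_\lambda(k)=\int_0^\infty e^{\lambda z}|f(k,z)|\,dz .
\]
Since $\sum_{j\in\mathbb Z^2}\langle j\rangle^{-3}\langle k_0-j\rangle^{-3}\le C\langle k_0\rangle^{-3}$, we have
\begin{equation}\label{alg}
\|a*b\|_\cA\le C\|a\|_\cA\|b\|_\cA,\qquad\|a\|_{L^1\cap L^2}\le C\|a\|_\cA\le C\|\jk^3a\|_{L^2}.
\end{equation}
Let $\rho_0>0$ and $\Theta\ge3$, and put
\[
\theta=\rho_0/T,\qquad\rho(t)=2\rho_0-\theta t,\qquad m(k)=\min(|k|,\theta/\nu).
\]
The function $m$ is subadditive. The wall norms are
\[
\|f\|_t=\sup_{\lambda\ge0}e^{-\Theta\tau\lambda^2}\big\|e^{\rho(t)m}[f]_\lambda\big\|_\cA,\qquad
\cN_t(f)=\|\jk f\|_t+\|z\pa_zf\|_t .
\]
Use $z\le\mu^{-1}e^{\mu z}$ with $\mu=(\eps+\tau\lambda)^{-1}$. This gives
\begin{equation}\label{mom}
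e^{-\Theta\tau\lambda^2}\big\|e^{\rho(t)m}[zf]_\lambda\big\|_\cA\le C_*(\eps+\tau\lambda)\|f\|_t .
\end{equation}
We attach one functional to each component:
\[
E_v(t)=\tau\|\om_v\|_{L^2}^2,\qquad E_m(t)=\|u_m\|_{L^\infty},\qquad E_b(t)=\cN_t(\hat W_b).
\]
All three are finite and continuous in time. For $E_b$ this holds because $m$ is bounded, $W_b$ is supported in $z\le3d$, and $u$ is horizontally smooth.

\subsection{Energy estimates}
In the next three propositions, and throughout Sections \ref{s4}--\ref{s7}, we assume that on some interval $[t_0,t_1]$ with $t_1\le T$,
\begin{equation}\label{boot}
E_v\le1,\qquad E_m\le1,\qquad E_b\le M .
\end{equation}

\begin{proposition}\label{Pm}
The following quantities are negligible, with a rate $c$ independent of $\rho_0,\Theta,M$:
\begin{gather*}
\|W-W_v\|_{L^2(z\ge d)},\qquad\|\om_v\|_{L^2(\cK'\setminus\cK)},\qquad\|Q_v\|_{L^2\cap L^\infty},\\
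\|Q_b\|_{H^3},\qquad\|u_m\|_{L^2\cap L^\infty},\qquad\|u_m\|_{H^5(z<3d)} .
\end{gather*}
Moreover, the mass of $\om_v$ in $\{|r-1|\ge t^{1/3}\}$ is $O(\tau^\infty)$.
\end{proposition}

\begin{proposition}\label{Pv}
We have $E_v\le\frac12$ and $\|u_v\|^2_{L^2}\le C\Lambda$. There are points $X(t)$ such that
\[
\|\om_v-G_\tau(\cdot-X)\|_{L^1}+|\log\nu|\,|X-(R,Z)|=o(1).
\]
For every $\varphi\in C^2(\cK')$,
\begin{equation}\label{weak}
\Big|\frac d{dt}\Big(\int\varphi\,\om_v\,dx-\varphi(1,Z_0(t))\Big)\Big|\le C\|\varphi\|_{C^2(\cK')} .
\end{equation}
\end{proposition}

\begin{proposition}\label{Pb}
The parameters $\rho_0,\Theta,M$ can be chosen, in terms of $H$ and $\delta$ only, so that \eqref{boot} holds at $t_0$, and so that \eqref{boot} on $[t_0,t_1]$ implies $E_b\le M/2$ and \eqref{thm3}.
\end{proposition}

\subsection{Proof of Theorem \ref{main}}
The three propositions improve each inequality in \eqref{boot}. By Lemma~\ref{vel} below, \eqref{boot} bounds $\|u\|_{L^\infty}$. Hence the regularized solution exists on $[t_0,T]$ and satisfies \eqref{boot} there. It also satisfies \eqref{thm1}--\eqref{thm3} on that interval, together with
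\[
\|u\|_{L^\infty}\le C\tau^{-3/4},\qquad\|u\|_{L^2}^2\le C\Lambda,\qquad\|u-u_v-u_v^*\|_{L^2}\le C\eps^{1/2}.
\]

Fix $\nu$ and let $t_0\to0$. We apply the energy inequality and the Aubin--Lions lemma on each interval $[t,T]$ with $t>0$. A subsequence converges to a Leray solution on these intervals, weakly in $L^2$ at each time. The limit is bounded there, hence smooth.

The estimates pass to the limit by lower semicontinuity. For $X(t)$ we take any limit point of the approximate centers. By \eqref{weak}, $\om_v(t)$ tends weakly to $\delta_{(1,H)}$ as $t\to0$, uniformly in $t_0\le t$. The last bound above then shows that $u(t)\to u_0$ in $L^1_{\rm loc}$. \qed

\section{Velocity estimates via the Biot--Savart law}\label{s4}

As $s\to0$, one has $F(s)=\log(8/\sqrt s)-2+O(s\log s)$, and this expansion can be differentiated \cite{FS,GS1}. Therefore, on $\cK'\times\cK'$,
\begin{equation}\label{Gexp}
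2\pi\cG(x,x')=\sqrt{rr'}\log\frac1{|x-x'|}+\beta(x,x'),\qquad\beta(x,x)=r(\log8r-2),
\end{equation}
where $\beta$ is symmetric and of class $C^1$. Differentiation gives the decomposition used in \cite{BCM}:
\begin{equation}\label{Kexp}
K(x,x')=\frac{(x-x')^\perp}{2\pi|x-x'|^2}-\frac{e_z}{4\pi r}\log^+\frac1{|x-x'|}+O(1).
\end{equation}

\begin{lemma}\label{vel}
Put $v=u_v^*+u_b$. The following estimates hold.
\begin{enumerate}
\item $0\le\tilde\xi\le C\tau^{-3/2}$ and $\int\tilde\om\,dx\le1$.
\item $|u|\le C\tau^{-3/4}$ everywhere, and $|u|\le C_*$ where $z\le5d$ or $r\le\frac18$.
\item $\|u_b\|_{C^1(\cK')}+\|u_b\|_{L^2}^2\le C_*\eps$, and $\|v\|_{C^1(\cK')}\le C$.
\item $\int\log^+\frac\eps{|x-x'|}\,\om_v(x')\,dx'\le C$, and $\int\log^+\frac1{|x-x'|}\,\om_v(x')\,dx'\le\Lambda+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The term $\frac2r\pa_r$ has a favorable sign in every $L^p(\R^3)$ estimate. So Nash's argument gives $\tilde\xi\le C(\nu(t-t_0))^{-3/2}$ for any divergence-free drift \cite[Lemma 3.8]{FS}. For $t\le2t_0$ we use the maximum principle instead. This proves (1).

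We have $\|u_v\|_{L^\infty}\le C\|\om_v\|_{L^1}^{1/2}\|\om_v\|_{L^\infty}^{1/2}$ by \cite{GS1}. Away from $\cK'$, the field $u_v$ is bounded. The field $u_v^*$ and its derivatives are bounded in the whole half-space. Also $\|u_b\|_{L^\infty}\le CM$, by \eqref{BS2} and \eqref{alg}. This proves (2).

The kernel in \eqref{BS} is at most $z'e^{-|k||z-z'|}$. For $z\ge6d$, the function $\hat A_b$ is a multiple of $e^{-|k|z}$, and $|\hat A_b|\le e^{-3d|k|}[z\hat W_b]_0$. Moreover,
\[
\|u_b\|_{L^2}^2\le C\int[z\hat W_b]_0\,[\hat W_b]_0\,dk .
\]
Now \eqref{mom} with $\lambda=0$ gives (3). Finally, (4) follows from the Cauchy--Schwarz inequality, $E_v\le1$, and (1).
\end{proof}

\begin{lemma}\label{reg}
For each $j$ there is $C_j$ such that $|\nabla^ju|\le\tau^{-C_j}$ in $\{z\ge d/4\}$. Let $\mathcal O\subset\{z>d/4\}$ be open, and let $\mathcal O'\subset\mathcal O$ be at a fixed positive distance from its complement. If $\cL w=0$ in $\mathcal O$ and $w(t_0)=0$ there, then
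\[
\|w(t)\|_{H^j(\mathcal O')}\le\tau^{-C_j}\sup_{\max(t_0,t/2)\le s\le t}\|w(s)\|_{L^2(\mathcal O)} .
\]
\end{lemma}

\begin{proof}
Rescale lengths by $\ell=\nu\tau$ and times by $\ell^2/\nu$. The viscosity becomes one, and the velocity is bounded by one. Spatial derivatives are then bounded by Serrin's interior argument \cite{Se}. That argument alternates local estimates for the vorticity equation and for the div--curl system, and does not involve the pressure. If the parabolic cylinder meets $t=t_0$, we use that the rescaled initial vorticity has bounded derivatives.

For the second assertion, the first form of $\cL$ in \eqref{L} is a parabolic system whose coefficients have bounded spatial derivatives after rescaling. We apply the local energy estimates on each cylinder and sum their squares over a covering of $\mathcal O'$.
\end{proof}

\section{Energy estimate in the middle region}\label{s5}

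\subsection{Confinement of the ring}
For small $\kappa>0$, let
\[
Z_\kappa(s)=H-\frac1{4\pi(1-\kappa)}\int_0^s\Lambda,\qquad
\sigma(s,x)=\dist\big(x,\{1\}\times[Z_\kappa(s),H]\big).
\]
Since $Z_0(T)=10d$, we can fix $\kappa_0$ so that $\{\sigma\le\kappa\}\subset\cK$ whenever $\kappa\le\kappa_0$ and $s\le T$.

\begin{lemma}\label{conf}
If $t^{1/3}\le\kappa\le\kappa_0$, then
\[
\int_{\{\sigma(t,\cdot)\ge\kappa\}}\tilde\om(t)\,dx\le C\exp(-c\kappa^2/\tau).
\]
\end{lemma}

\begin{proof}
Fix $t$, and put $a=\kappa/8$ and $y=\sigma(s,x)-as/t$. Let $m_0=1$ and
\[
m_j=\sup_{t_0\le s\le t}\int_{\{y\ge2ja\}}\tilde\om(s)\,dx,\qquad j=1,2,3 .
\]
It suffices to bound $m_3$.

Fix $j$, let $J=[(2j-1)a,2ja]$, and let $\lambda\ge1/a$. Define $w(y)$ by requiring that it vanish to the left of $J$ and that
\[
1+w'(y)=\exp\big(\lambda\dist(y,\R\setminus J)\big).
\]
We regard $w$ and $w'$ as functions of $(s,x)$. On the support of $w'$ we have $a\le\sigma\le\kappa$, so $\zeta=1$ and $|r-1|\le\kappa$ there. The function $\log(1+w')$ is $\lambda$-Lipschitz, and $\nabla\sigma$ is $C/a$-Lipschitz on $\{\sigma\ge a\}$. Hence
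\begin{equation}\label{wlip}
|\nabla w(x)-\nabla w(x')|\le C\lambda|x-x'|\big(2+w'(x)+w'(x')\big),\qquad|\nabla^2w|\le C\lambda(1+w').
\end{equation}
Set $I=\int w'\tilde\om\,dx$. The flux of $\tilde\om$ through the axis has a favorable sign, so
\[
\frac d{ds}\int w\tilde\om\,dx\le\int w'\Big(\pa_s\sigma-\frac at+u\cdot\nabla\sigma\Big)\tilde\om\,dx+C\nu\lambda(I+1).
\]

By \eqref{Kexp} and Lemma~\ref{vel}, on the support of $w'$,
\[
u=\int\frac{(x-x')^\perp}{2\pi|x-x'|^2}\,\om_v(x')\,dx'-b\,e_z+O(1),\qquad0\le b\le|Z_\kappa'|+C .
\]
Below the segment, $\pa_z\sigma<0$ and $\pa_s\sigma=|Z_\kappa'|\pa_z\sigma$. Elsewhere, $\pa_z\sigma\ge0$ and $\pa_s\sigma=0$. In both cases $\pa_s\sigma-b\,\pa_z\sigma\le C$.

It remains to treat the singular integral. Points $x'$ with $y(x')<(2j-2)a$ are at distance at least $a$ from the support of $w'$, so they contribute at most $CI/a$. For the other points we symmetrize in $(x,x')$ and use \eqref{wlip}. They contribute at most $C\lambda m_{j-1}(I+1)$. Altogether,
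\[
\frac d{ds}\int w\tilde\om\,dx\le\Big(-\frac at+\frac Ca+C\lambda(m_{j-1}+\nu)\Big)I+C\lambda(m_{j-1}+\nu).
\]

The ratio $a^2/t\ge T^{-1/3}/64$ is large. We may therefore take $\lambda=ca/(t(m_{j-1}+\nu))$, with $c$ so small that the coefficient of $I$ is negative. Since $w\tilde\om=0$ at time $t_0$, we obtain $\int w\tilde\om\le Ca$. To the right of $J$ we have $w\ge\frac a2(e^{\lambda a/4}-1)$. Thus
\[
m_j\le C\exp\Big(-\frac P{m_{j-1}+\nu}\Big),\qquad P=\frac{c\kappa^2}t\ge c|\log\nu|^{1/3}.
\]
This gives successively $m_1\le Ce^{-P/2}$, then $m_2\le\nu$, and then $m_3\le Ce^{-P/2\nu}$.
\end{proof}

\subsection{Proof of Proposition \ref{Pm}}
The choice $\kappa=t^{1/3}$ in Lemma~\ref{conf} gives the last assertion. The choice $\kappa=\kappa_0$ shows that the mass of $\tilde\om$ outside $\cK$ is negligible. By Lemma~\ref{vel}(1), so is its $L^2$ norm on bounded sets outside $\cK$. Lemma~\ref{reg} then gives the bound on $Q_v$.

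Next, $w=W-W_v$ solves $\cL w=-Q_v$. At time $t_0$ it is supported in $z\le d/4$. Fix $t$ and let
\[
\phi(z)=\chi_0(z)e^{\lambda\min(z,d)},\qquad\lambda=\frac{c'}{\nu t},
\]
where $\chi_0=0$ for $z\le d/4$ and $\chi_0=1$ for $z\ge d/2$. We test the second form of \eqref{L} with $\phi^2w$.

The terms containing $\chi_0'$ are at most $C_*e^{\lambda d}$. Indeed, for $d/4\le z\le d/2$ we have
\[
|\hat w|=|\hat W_b|\le\tfrac4d[z\pa_z\hat W_b]_0 .
\]
In the stretching term, we use $|u^r/r|\le C(\nu s)^{-3/4}$ for $r\ge\frac18$. For $r\le\frac18$ we use $|u|\le C_*$ and $|w|/r\le|\nabla w|$, and absorb the gradient in the dissipation. The result is
\[
\frac d{ds}\|\phi w\|_{L^2}^2\le\Big(C\nu\lambda^2+C_*\big(\lambda+\nu^{-1}+(\nu s)^{-3/4}\big)\Big)\|\phi w\|_{L^2}^2+C_*e^{\lambda d}+e^{2\lambda d}\|Q_v\|_{L^2}^2 .
\]
Since $T\to0$, the integral of the coefficient over $[t_0,t]$ is at most $(Cc'^2+o(1))/\tau$. Gronwall's lemma gives
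\[
\|w(t)\|_{L^2(z\ge d)}^2\le e^{(Cc'^2+o(1))/\tau}\big(C_*e^{-c'd/\tau}+e^{-c/\tau}\big).
\]
This is negligible if $c'$ is small in terms of $H$ and $\delta$.

By Lemma~\ref{reg}, $W$ is then negligible in $H^j(\frac32d<z<4d)$ for each $j$. This gives the bound on $Q_b$. The field $W_m=(1-\chi)w$ is negligible in $L^2$, and it is bounded by a power of $1/\tau$. So it is negligible in $L^2\cap L^4$, and therefore $u_m$ is negligible in $L^\infty$.

Finally, we test the equation for $W_m$ in \eqref{three} with its potential $A_m$. The sources are supported in $z\le H+3$, where Poincar\'e's inequality applies to $A_m$. We obtain
\[
\frac d{dt}\|u_m\|_{L^2}\le C\big(\|u\|_{L^\infty}\|W_m\|_{L^2}+\|Q_v\|_{L^2}+\|Q_b\|_{L^2}\big).
\]
As $u_m(t_0)=0$, the norm $\|u_m\|_{L^2}$ is negligible. Elliptic regularity gives
\[
\|u_m\|_{H^5(z<3d)}\le C\big(\|u_m\|_{L^2}+\|W_m\|_{H^4(z<4d)}\big),
\]
which completes the proof. \qed

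\section{Energy estimate near the vortex ring}\label{s6}

We abbreviate
\[
\av\varphi=\int\varphi\,\om_v\,dx,\qquad\aav\Phi=\iint\Phi(x,x')\,\om_v(x)\om_v(x')\,dx\,dx' .
\]
By \eqref{three} and Proposition~\ref{Pm},
\begin{equation}\label{test}
\frac d{dt}\av\varphi=\av{(u_v+v)\cdot\nabla\varphi+\nu(\pa_r^2+\pa_z^2-r^{-1}\pa_r)\varphi}+O(\tau^\infty)\|\varphi\|_{C^1}.
\end{equation}
In particular, $1-O(\tau^\infty)\le\av1\le1$.

\subsection{Sharp decay of Lebesgue norms}

\begin{lemma}\label{Lp}
For $1<p\le2$,
\[
\|\om_v(t)\|_{L^p}\le(1+Ct^{1/3})\|G_\tau\|_{L^p},\qquad4\pi\nu\int r\om_v^2\,dx\le\frac{1+Ct^{1/3}}{2t}.
\]
\end{lemma}

\begin{proof}
Let $h=(4\pi\tau\om_v/r)^{p/2}$ and $N(p,t)=(4\pi\tau)^{-1}\int h^2r\,dx$. H\"older's inequality gives $N\ge c\tau$. The transport term does not contribute to $\pa_tN$, so
\[
t\pa_tN=(p-1)\Big(N-\frac1{\pi p}\int|\nabla h|^2r\,dx\Big)+O(\tau^\infty).
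\]
We use the logarithmic Sobolev inequality in $\R^2$ \cite[Theorem 8.14]{LL}:
\[
\frac{a^2}\pi\int|\nabla f|^2\ge\int f^2\log\frac{f^2}{\|f\|_{L^2}^2}+(2+\log a^2)\|f\|_{L^2}^2,\qquad a>0 .
\]
Take $f=\sqrt r\,h$ and $a^2=4\pi\tau/p$. Then
\[
\int|\nabla f|^2dx=\int|\nabla h|^2r\,dx+O(\tau N).
\]
By the last assertion of Proposition~\ref{Pm}, we also have
\[
\frac1{4\pi\tau}\int f^2\log f^2\,dx=p\pa_pN+O(t^{1/3}N).
\]
It follows that
\[
t\pa_tN\le(p-1)\big(N\log(pN)-N-p\pa_pN\big)+Ct^{1/3}N .
\]
For $n=p^{-1}\log(pN)$, this reads
\[
t\pa_tn+p(p-1)\pa_pn\le Ct^{1/3}.
\]

We integrate along the curve $1-1/p(s)=(1-1/p)s/t$, which stays in $(1,2]$ for $t_0\le s\le t$. The choice of $\om^{\rm in}$ gives $n(\cdot,t_0)\le Ct_0^{1/3}$. Hence $pN(p,t)\le1+Ct^{1/3}$. Since $(4\pi\tau)^{p-1}\|G_\tau\|_{L^p}^p=1/p$, and $r=1+O(t^{1/3})$ outside a set carrying mass $O(\tau^\infty)$, both estimates follow.
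\end{proof}

In particular, $E_v\le(1+o(1))/8\pi\le\frac12$.

\subsection{Concentration}
Define
\[
\cE=2\pi\aav\cG=\|u_v\|^2_{L^2(\R^3)},\qquad\bar R=\av{r^2}^{1/2},\qquad\bar Z=\av z .
\]
By \eqref{Gexp} and Lemma~\ref{vel}(4), we have $\cE\le C\Lambda$.

Take $\varphi=r^2$ in \eqref{test}. The viscous term vanishes. The self-induced term also vanishes, because $\pa_z\cG$ is antisymmetric. Hence
\begin{equation}\label{Rdot}
\bar R\bar R'=\av{rv^r}+O(\tau^\infty),\qquad\bar R=1+O(t).
\end{equation}

The stream function $\psi=\int\cG(\cdot,x')\om_v(x')\,dx'$ satisfies $u_v\cdot\nabla\psi=0$ and $(\pa_r^2+\pa_z^2-r^{-1}\pa_r)\psi=-r\om_v$. Therefore
\[
\cE'=2\pi\aav{(v(x)\cdot\nabla_x+v(x')\cdot\nabla_{x'})\cG}-4\pi\nu\int r\om_v^2\,dx+O(\tau^\infty).
\]
We insert \eqref{Gexp}, and use Lemma~\ref{Lp} and the Lipschitz bound on $v$. This gives
\begin{equation}\label{Edot}
\cE'\ge\aav{\sqrt{r'/r}\;v^r(x)\log\frac1{|x-x'|}}-\frac1{2t}-Ct^{-2/3}.
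\end{equation}

Set $\cH(f)=-\iint\log|\eta-\eta'|\,f(\eta)f(\eta')\,d\eta\,d\eta'$. A Gaussian integral gives $\cH(G)=\frac12(\gamma_E-\log8)$. By \eqref{Gexp},
\begin{equation}\label{E0}
\cE(t_0)-\Lambda(t_0)\bar R(t_0)=\log8-2+\cH(G)+o(1).
\end{equation}
The first term on the right of \eqref{Edot} is $O(\Lambda)$, so its time integral is bounded. Since $\Lambda'=-1/2t$, we obtain $\cE\ge\Lambda-C$.

On the other hand, H\"older's inequality gives $\av{\sqrt r}^2\le\bar R$. So \eqref{Gexp} implies
\begin{equation}\label{Eup}
\cE\le\Lambda\bar R+\aav{\sqrt{rr'}\log\frac\eps{|x-x'|}}+\aav\beta .
\end{equation}
We compare the two bounds, using $\Lambda(\bar R-1)=O(1)$ and Lemma~\ref{vel}(4). The result is
\begin{equation}\label{logm}
\aav{\Big|\log\frac{|x-x'|}\eps\Big|}\le C .
\end{equation}
By averaging, there is a point $X=X(t)$ with
\begin{equation}\label{conc}
\av{\log(2+|x-X|/\eps)}\le C,\qquad\av{|x-X|}\le C/\Lambda .
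\end{equation}
The second bound follows from the first by splitting at $|x-X|=\eps^{1/2}$. In particular, $X=(1,\bar Z)+O(1/\Lambda)$.

We can now prove \eqref{weak}. Insert \eqref{Kexp} in \eqref{test} and symmetrize the singular term. Then \eqref{logm} and \eqref{conc} give
\[
\frac d{dt}\av\varphi=-\frac1{4\pi}\aav{\frac{\pa_z\varphi(x)}r\log^+\frac1{|x-x'|}}+O(\|\varphi\|_{C^2})
=-\frac\Lambda{4\pi}\pa_z\varphi(X)+O(\|\varphi\|_{C^2}).
\]
The choice $\varphi=z$ yields $\bar Z=Z_0+O(t)$. Hence $X=(1,Z_0)+O(1/\Lambda)$, and \eqref{weak} follows.

\subsection{The Gaussian profile}
By \eqref{logm} and \eqref{conc}, the first term on the right of \eqref{Edot} equals $\Lambda v^r(X)+O(1)$. By \eqref{Rdot}, the quantity $\Lambda\bar R'$ has the same expansion. Thus
\[
(\cE-\Lambda\bar R)'\ge-Ct^{-2/3}.
\]
We integrate this from \eqref{E0} and compare with \eqref{Eup}.

Introduce the self-similar profile $\Omega(\eta)=\tau\om_v(X+\eps\eta)$. The second term on the right of \eqref{Eup} is $\cH(\Omega)+O(t^{1/3})$. The third is $\log8-2+O(1/\Lambda)$. Consequently,
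\[
\cH(\Omega)\ge\cH(G)-o(1).
\]
By Lemma~\ref{Lp} and \eqref{conc}, Lemma~\ref{rigid} of the appendix applies to any sequence of such profiles with $\nu\to0$. We may therefore redefine $X(t)$ so that
\begin{equation}\label{gauss}
\int\log(2+|\eta|)\,|\Omega-G|\,d\eta=o(1),\qquad\cH(\Omega)=\cH(G)+o(1).
\end{equation}
Splitting again at $|x-X|=\eps^{1/2}$, we find
\begin{equation}\label{conc2}
\av{|x-X|}+|X-(\bar R,\bar Z)|=o(1)/\Lambda .
\end{equation}

\subsection{The trajectory}
By Lemma~\ref{vel}(3) and \eqref{conc2}, we have $v(X)=V(\bar R,\bar Z)+o(1)$. So \eqref{Rdot} gives
\[
\bar R'=V^r(\bar R,\bar Z)+o(1).
\]
Next take $\varphi=z$ in \eqref{test}. Differentiating \eqref{Gexp} and symmetrizing the most singular term, we obtain
\[
-4\pi\av{u_v^z}=\aav{\frac{\sqrt{r'}}{r^{3/2}}\log\frac1{|x-x'|}}+\aav{\frac{(r-r')^2}{\sqrt{rr'}\,|x-x'|^2}}+\aav{\frac2r\pa_r\beta}.
\]
By \eqref{gauss} and \eqref{conc2}, the three terms equal, up to $o(1)$,
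\[
\Lambda/\bar R+\cH(G),\qquad\tfrac12,\qquad\log8-1 .
\]
Their sum is $\Lambda/\bar R+\hat v$. Since $\bar R=1+O(t)$, the pair $(\bar R,\bar Z)$ solves \eqref{DS} up to an error $o(1)$.

At time $t_0$ this pair differs from $(R,Z)$ by $O(t_0)$. The right side of \eqref{DS} has Lipschitz constant $C\Lambda$, whose time integral is bounded. Gronwall's lemma gives $|(\bar R,\bar Z)-(R,Z)|=o(1)T$. Together with \eqref{gauss} and \eqref{conc2}, this proves Proposition~\ref{Pv}. \qed

\section{Energy estimate near the boundary}\label{s7}

Let $c$ be the rate in Proposition~\ref{Pm}. We fix $\rho_0\le d/2$ and $\Theta\ge3$ so that
\[
2\rho_0^2+\frac{9d^2}{4\Theta}\le\frac c2 .
\]
For $z\le3d$, the weights in $\|\cdot\|_t$ then satisfy
\begin{equation}\label{cost}
e^{\rho(t)m(k)}e^{\lambda z-\Theta\tau\lambda^2}\le\exp\Big(\frac{2\rho_0^2}{\nu T}+\frac{z^2}{4\Theta\tau}\Big)\le e^{c/2\tau}.
\end{equation}
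So the quantities of Proposition~\ref{Pm} remain negligible after multiplication by these weights.

\subsection{Semigroup estimates}

\begin{lemma}\label{stokes}
Let $b(t,k,z)$ be supported in $z\le3d$ and solve
\[
(\pa_t-\nu\pa_z^2+\nu|k|^2)b=f,\qquad\cT b|_{z=0}=0,\qquad b(t_0)=0 .
\]
Then $\cN_t(b)\le C_*T\sup_{t_0\le s\le t}\|f(s)\|_s$.
\end{lemma}

\begin{proof}
The function $q=\cT b$ solves the same equation with source $\cT f$ and a homogeneous Dirichlet condition. We solve for $q$ by odd reflection and apply $|k|-\pa_z$. This gives $b(t)=\int_{t_0}^t\mathcal S(t-s)f(s)\,ds$, where
\[
\mathcal S(\sigma)f(z)=e^{-\nu\sigma|k|^2}\int_0^\infty\Big(\int_\R g_{\nu\sigma}(z-y)\,\pi_{z'}(dy)\Big)f(z')\,dz'
\]
and
\[
\pi_{z'}=\delta_{z'}+\delta_{-z'}-2e^{-|k|z'}\delta_0-2|k|e^{-|k|(z'+y)}\mathbf 1_{(-z',0)}(y)\,dy .
\]
The measure $\pi_{z'}$ is supported in $[-z',z']$ and has total variation at most $6$. We also have
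\[
\int_\R e^{\lambda z}g_s(z-y)\,dz=e^{\lambda y+s\lambda^2},\qquad
|zg_s'(z-y)|\le C(1+|y|s^{-1/2})\,g_{2s}(z-y).
\]
Therefore
\begin{align*}
[\mathcal S(\sigma)f]_\lambda&\le Ce^{\nu\sigma(2\lambda^2-|k|^2)}[f]_\lambda,\\
[z\pa_z\mathcal S(\sigma)f]_\lambda&\le Ce^{\nu\sigma(2\lambda^2-|k|^2)}\big([f]_\lambda+(\nu\sigma)^{-1/2}[zf]_\lambda\big).
\end{align*}

Passing from the weights at time $s=t-\sigma$ to those at time $t$ produces the factor $e^{-\Theta\nu\sigma\lambda^2-\theta\sigma m(k)}$. By the definition of $m$, we have $\nu|k|^2+\theta m(k)\ge\theta|k|$. We now apply Minkowski's inequality on each ball $|k-k_0|\le1$, together with \eqref{mom}. It remains to note that
\begin{gather*}
\int_0^t\langle k_0\rangle e^{-\theta\sigma(|k_0|-1)_+}\,d\sigma\le C(\theta^{-1}+T)\le C_*T,\\
\int_0^t\Big(1+\frac{\eps+\tau\lambda}{\sqrt{\nu\sigma}}\Big)e^{-\nu\sigma\lambda^2}\,d\sigma\le Ct .\qedhere
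\end{gather*}
\end{proof}

\subsection{Estimate of the slip velocity}
Let $U=\cT(\hat W_v+\hat W_m)|_{z=0}$ for $t\ge t_0$, and set $U=U^{\rm in}$ on $[0,t_0]$. Let $\hat U_0$ be the Fourier transform of $U_0e_r$. We denote by $\Var$ the total variation on $[0,t_1]$, including the jump at $t=0$, in the norm $\|\jk^6e^{d|k|}\cdot\|_{L^2}$.

\begin{lemma}\label{slip}
We have $\Var U\le C$ and $\Var(U-\hat U_0)\le CT$.
\end{lemma}

\begin{proof}
The contribution of $W_v$ to $U$ is $\av{\varphi_k}$, and $\hat U_0=\varphi_k(1,Z_0)$, where
\[
\varphi_k(r,z)=re^{-|k|z}\int_0^{2\pi}e^{-irk\cdot e_r(\vartheta)}e_r(\vartheta)\,d\vartheta,\qquad
\|\varphi_k\|_{C^2(\cK')}\le C\jk^2e^{-6d|k|}.
\]
Since $Z_0$ is monotone, $\Var\hat U_0\le C$. By \eqref{weak}, the variation of $\av{\varphi_k}-\hat U_0$ on $[t_0,t_1]$ is at most $CT$. The interval $[0,t_0]$ contributes at most $C(t_0\Lambda(t_0)+\tau_0^{1/3})\le CT$.

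For the contribution of $W_m$, we multiply its equation by $e^{-|k|z}$ and integrate in $z$. The viscous term vanishes, because $W_m=0$ for $z\le2d$. We obtain
\[
\big|\pa_t\cT\hat W_m(k,0)\big|\le C\jk e^{-2d|k|}\Big(\|\widehat{u\otimes W_m}\|_{L^2_z}+\|\hat Q_v\|_{L^2_z}+\|\hat Q_b\|_{L^2_z}\Big).
\]
By Proposition~\ref{Pm}, this is negligible in the required norm.
\end{proof}

\subsection{Proof of Proposition \ref{Pb}}
The no-slip condition says that $\cT\hat W_b|_{z=0}=-U$. Hence $b=\hat W_b-S[U]$ satisfies the hypotheses of Lemma~\ref{stokes}, with
\[
f=-\hat B+\hat Q_b-(\pa_t-\nu\pa_z^2+\nu|k|^2)S[U],
\]
where
\[
B=\frac{u^z}z\,z\pa_zW_b-(\dv_hu^h)W_b+\nabla_h(u^h\cdot W_b).
\]

\emph{The Stokes layer.} For $i,j\le1$ we have
\[
|(z\pa_z)^i\pa_z^j(\chi_1E(\sigma,\cdot))|\le Cg_{2\nu\sigma}.
\]
Moreover, $E$ solves the one-dimensional heat equation, and on the support of $\chi_1'$ its first two derivatives obey the same bound. Since $2\rho_0\le d$ and $\Theta\ge3$, we deduce
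\begin{equation}\label{SUest}
\cN_t(S[U])+\big\|(\pa_t-\nu\pa_z^2+\nu|k|^2)S[U]\big\|_t\le C\Var U\le C_0 .
\end{equation}
The constant $C_0$ depends only on $H$ and $\delta$. The same bound holds for $\cN_{t_0}(S[U^{\rm in}])=E_b(t_0)$. We fix $M=2C_0+2$. Since $E_m(t_0)=0$ and $E_v(t_0)=1/8\pi+o(1)$, condition \eqref{boot} holds strictly at $t_0$.

\emph{The nonlinear term.} Let $\mathcal U(k)=\jk\sup_{z\le3d}|\hat u^h(k,z)|$. Incompressibility gives $|\hat u^z|/z\le\mathcal U$ for $z\le3d$. Thus
\[
[\hat B]_\lambda\le C\,\mathcal U*\big([\jk\hat W_b]_\lambda+[z\pa_z\hat W_b]_\lambda\big).
\]
By \eqref{BS2}, the layer contributes at most $[\jk\hat W_b]_0$ to $\mathcal U$. The ring and its image contribute at most $C\jk e^{-3d|k|}$. The contribution of $u_m$ to $\|e^{\rho m}\mathcal U\|_\cA$ is negligible, by Proposition~\ref{Pm} and \eqref{cost}. So
\[
\|e^{\rho m}\mathcal U\|_\cA\le C(1+M).
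\]
The subadditivity of $m$ and \eqref{alg} now give $\|\hat B\|_t\le CM(1+M)$.

\emph{Conclusion.} The term $\|\hat Q_b\|_t$ is negligible, again by Proposition~\ref{Pm} and \eqref{cost}. Lemma~\ref{stokes} therefore yields
\[
\cN_t(\hat W_b-S[U])\le C_*T .
\]
By \eqref{SUest}, we obtain $E_b\le C_0+C_*T\le M/2$ for small $\nu$.

Finally, Lemma~\ref{slip} and the first inequality in \eqref{SUest} give $\cN_t(S[U]-S[\hat U_0])\le CT$. Since $-\pa_zE=2g_{\nu\sigma}$, the function $S[\hat U_0]$ differs from $\widehat{\om_Se_r}$ by $O(\eps)$ in $L^1_kL^1_z$. As $\om=\om_b$ for $z\le d$, Fourier inversion gives \eqref{thm3}. \qed

\appendix
\section{A technical lemma}

We use the sharp form of Young's inequality with its cases of equality \cite{BL,Li}. For $s>0$ and $1<p<2$, the quotient $\|e^{s\Delta}f\|_{L^2}/\|f\|_{L^p}$ attains its maximum over nonnegative functions on $\R^2$, and every maximizer is a Gaussian.

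For a Gaussian whose covariance has eigenvalues $2a_1$ and $2a_2$, the quotient is proportional to $\prod_ia_i^{(1-1/p)/2}(a_i+s)^{-1/4}$. Hence, when
\begin{equation}\label{ps}
1-\frac1p=\frac1{2(1+s)},
\end{equation}
the maximizers are exactly the multiples of translates of $G$.

\begin{lemma}\label{rigid}
Let $f_n\ge0$ satisfy $\int f_n\to1$ and $\sup_n\int\log(2+|\eta|)f_n<\infty$. Assume that
\[
\limsup\|f_n\|_{L^p}\le\|G\|_{L^p}\quad(1<p\le2),\qquad\liminf\cH(f_n)\ge\cH(G).
\]
Then $\cH(f_n)\to\cH(G)$. Moreover, along a subsequence and after a fixed translation,
\[
\int\log(2+|\eta|)\,|f_n-G|\,d\eta\to0 .
\]
\end{lemma}

\begin{proof}
Every subsequence has a further subsequence that converges weakly in $L^2$ to some $f$. By tightness, $\int f=1$. Also $\|f\|_{L^p}\le\|G\|_{L^p}$, and $f$ has a finite logarithmic moment.

Write $-\log|\eta|=\log^+(1/|\eta|)-\log^+|\eta|$. Convolution with the first kernel is locally compact on $L^2$, so its contribution to $\cH(f_n)$ converges. The quadratic functional with kernel $\log^+|\eta|$ is lower semicontinuous. Hence
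\[
\cH(f)\ge\limsup\cH(f_n)\ge\cH(G).
\]

Frullani's formula states that
\[
-\log|\eta|=\int_0^\infty\big(e^{-|\eta|^2/8s}-e^{-1/8s}\big)\frac{ds}{2s}.
\]
Since $f$ and $G$ have the same mass, it gives
\[
\cH(f)-\cH(G)=4\pi\int_0^\infty\big(\|e^{s\Delta}f\|_{L^2}^2-\|e^{s\Delta}G\|_{L^2}^2\big)\,ds .
\]
By the sharp Young inequality with $p$ as in \eqref{ps}, the integrand is nonpositive. It must therefore vanish for almost every $s$. Then $f$ is a maximizer, so it is a translate of $G$. In particular, $\cH(f_n)\to\cH(G)$.

Since $\limsup\|f_n\|_{L^2}\le\|f\|_{L^2}$, the convergence is strong in $L^2$. By tightness it is strong in $L^1$. The integrals of $\log^+|\eta-\eta'|\,f_n(\eta)f_n(\eta')$ also converge, so these functions converge in $L^1(\R^4)$ by Scheff\'e's lemma. Restricting to $|\eta'|\le1$ shows that $\log(2+|\eta|)f_n$ has uniformly small tails. This proves the last assertion.
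\end{proof}

\end{document}
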